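\documentclass[reqno,a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{On flows of infinite lattice systems with Sobolev interactions:\\
the critical exponent of the DiPerna--Lions theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

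\maketitle

\section{Introduction}

The purpose of this paper is to determine when the theory of DiPerna and
Lions holds in the thermodynamic limit, that is, for infinitely many
ODEs, indexed by $\Z^d$ and coupled by weakly differentiable
interactions. In finite dimensions, a divergence-free vector field of
class $W^{1,1}$ \cite{DL}, or even $BV$ \cite{A}, has a unique
measure-preserving flow. In Wiener spaces the first results
\cite{Cr}, \cite{Pe}, \cite{BMW} required exponential integrability of
the derivative. Ambrosio and Figalli \cite{AF} replaced this by
$q$-integrability of its Hilbert--Schmidt norm, and Trevisan \cite{Tr}
reached the class $BV$; see also \cite{AT}, \cite{DFR}, \cite{KR}. These
results control some norm of the derivative as a whole, and this leaves
out the typical systems of statistical mechanics. Indeed, if a
translation invariant local interaction is not globally Lipschitz, then
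the derivative of the vector field is an unbounded operator at almost
every configuration.

We show that for such systems the theory holds exactly when the
interaction is of class $W^{1,p}$ with $p\geq d$ and $p>1$. In all other
cases uniqueness can fail, even for smooth nearest neighbour systems in
a stationary state.

Let us describe the setting. Given a countable set $I$, we endow
$E=\R^I$ with the product $\g$ of standard Gaussians. A \emph{vector
field} is a family $b=(b^i)_{i\in I}$ of Borel functions in
$L^1\bigl((0,T);L^1(\g)\bigr)$. No summability in $i$ is required, so
$b$ need not take values in the Cameron--Martin space. We say that $b$
is \emph{divergence-free} if, for a.e.\ $t$, we have
$\int b_t\cdot\n\phi\,d\g=0$ for all smooth cylindrical $\phi$. A
\emph{trajectory} is a path $\omega:[0,T]\to E$ such that
$$
\omega_i(t)=\omega_i(0)+\int_0^t b^i_s(\omega(s))\,ds
\qquad\forall i\in I,\ \forall t\in[0,T],
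$$
the integrals being absolutely convergent.

\begin{definition}[Regular flows and well-posedness]\label{dflow}
A Borel map $X:[0,T]\times E\to E$ is a {\em regular flow} of $b$ if
$X(\cdot,x)$ is a trajectory starting from $x$ for $\g$-a.e.\ $x$, and
$X(t,\cdot)_\#\g\leq C\g$ for all $t$. We say that $b$ is {\em well
posed} if the continuity equation
\begin{equation}\label{ce}
\frac{d}{dt}u_t+{\rm div}_\g(b_tu_t)=0
\end{equation}
has no bounded solution with $u_0=0$ other than $u=0$.
\end{definition}

A divergence-free field which is well posed has a unique regular flow.
This flow preserves $\g$ and is stable under approximations of $b$
(Proposition~\ref{pflow}). If $b$ is not well posed, there is a random
trajectory which has law $\g$ at all times and is not determined by its
starting point (Remark~\ref{rrandom}).

For lattice systems $E=(\R^m)^{\Z^d}$, and we write $x_i,\,b^i\in\R^m$
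for the components at the site $i$. The field has \emph{finite range}
if, for some $R$, each $b^i$ depends only on the $x_k$ with
$|k-i|\leq R$. Our main result is the following.

\begin{theorem}[The critical exponent]\label{main1}
Let $d\geq1$ and $1\leq p<\infty$. Consider the divergence-free fields
of finite range on $(\R^m)^{\Z^d}$, $m\geq 1$, which satisfy
\begin{equation}\label{w1p}
\int_0^T\sup_{i\in\Z^d}\|b^i_t\|_{W^{1,p}(\g)}\,dt<\infty.
\end{equation}
\begin{itemize}
\item[(a)] If $p\geq d$ and $p>1$, all of them are well posed.
\item[(b)] If $p<d$, there is one which is smooth, autonomous,
translation invariant, of nearest neighbour type, and not well posed.
\item[(c)] If $p=d=1$, there is one which is smooth, translation
invariant, of nearest neighbour type, and not well posed.
\end{itemize}
\end{theorem}

In particular, the $W^{1,1}$ theorem of DiPerna and Lions and Ambrosio's
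$BV$ theorem are already false for infinite chains. On the other hand,
uniqueness of flows in the range (a) does not depend on the invariance
of $\g$. It holds for all states whose local marginals have Gaussian
upper bounds, and so it applies to anharmonic crystals with Sobolev
forces in such states (Theorem~\ref{tgibbs}).

For interactions with polynomial decay no finite $p$ suffices, and the
exponential integrability of the earliest papers turns out to be the
right condition.

\begin{theorem}[Long range interactions]\label{main2}
Let $\nu>2d$. Consider the divergence-free fields with
$b^i_t\in W^{1,2}(\g)$ and
$$
|\n_{x_k}b^i_t(x)|\leq g_i(t,x)\,(1+|i-k|)^{-\nu}
\qquad\forall i,\,k\in\Z^d.
$$
\begin{itemize}
\item[(a)] If $\sup_{i,t}\int\exp(cg_i)\,d\g<\infty$ for some $c>0$,
then $b$ is well posed.
\item[(b)] There is an autonomous, translation invariant field which is
not well posed, although $\sup_i\int\exp(g_i^\vartheta)\,d\g<\infty$ for
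all $\vartheta\in(0,1)$.
\end{itemize}
\end{theorem}

Both positive statements come from a criterion in which no lattice
appears. It allows the finite sections of the derivative to grow like
the logarithm of the inverse of the Galerkin error, and slightly faster.

\begin{theorem}[Fields with unbounded derivative]\label{main3}
Let $b$ be a divergence-free field on $\R^I$ whose components have, for
a.e.\ $t$, weak partial derivatives in $L^1(\g)$. Let $w_i>0$ be
weights, let $I_1\subset I_2\subset\cdots$ be finite sets with union
$I$, and let $\E_N$ be the conditional expectation given
$(x_i)_{i\in I_N}$. Assume that:
\begin{itemize}
\item[(i)] $\displaystyle\e_N:=\int_0^T\!\!\int_E\Bigl(\sum_{i\in I_N}
w_i^2|b^i_t-\E_Nb^i_t|^2\Bigr)^{1/2}d\g\,dt\leq Ce^{-N}$;
\item[(ii)] there are $q\in(1,\infty)$,
$g\in L^1\bigl((0,T);L^q(\g)\bigr)$ and numbers $\Lambda_N\geq1$ with
$\sum_N1/\Lambda_N=\infty$ such that, almost everywhere,
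$$
\Bigl|\sum_{i,k\in I_N}w_i^2\,\p_kb^i\,h_ih_k\Bigr|\leq
\Lambda_N\,g\sum_{i\in I_N}w_i^2h_i^2\qquad\forall h\in\R^{I_N}.
$$
\end{itemize}
Then $b$ is well posed.
\end{theorem}

Let us compare these statements with earlier work. For locally Lipschitz
lattice systems, uniqueness goes back to Lanford, Lebowitz and Lieb
\cite{LLL}; see \cite{DF} for an approach through scales of Banach
spaces. There one restricts the growth in $|i|$ of the Lipschitz
constants along the solutions. Theorem~\ref{main1}(a) removes the
Lipschitz regularity. Part (b) shows that some growth restriction is
needed even for almost every initial point, and even among evolutions
which preserve the reference measure. When $w_i=1$, $\Lambda_N=1$ and $b$
takes values in the Cameron--Martin space, Theorem~\ref{main3} is the
divergence-free case of \cite{AF}, for bounded solutions, with the
operator norm in place of the Hilbert--Schmidt norm; this case is
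essentially contained in \cite{AT}. Our proof uses the interpolation of
the commutator along the semigroup introduced in \cite{AT}. Its
combination with a square function appears, in finite dimensions, in
\cite{BCDJ}, and the summation over scales with Osgood weights is the
method of De Philippis and Franchi \cite{DPF} (see \cite{LL} for the
Lagrangian side). What has to be added here is that the estimates do not
depend on the dimension, so that the dimension can increase with the
scale.

Most of the paper is devoted to the counterexamples. The exponent $d$
comes from the following count. A perturbation at distance $L$ reaches a
given site attenuated by a factor of roughly $e^{-L}$, while the largest
Lipschitz constant within distance $L$ can be of order $L^{d/p}$. If
$p<d$, a rare site can then restore the signal to unit size, and relay
it to sites which are closer, less rare and less powerful. In this way
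information arrives from infinity in finite time. The picture is
inspired by Lorenz's cascade of errors \cite{Lo} and by the avalanches
of De Roeck and Huveneers \cite{DRH}. The main difficulty is that
infinitely many such sites react to one another, and their signals might
cancel. We exclude this by attaching to each signal a random phase, read
from the initial datum, and using the subharmonicity of $\log|z|$.

For $p=d=1$ the same count predicts uniqueness. The prediction is wrong
because Bressan's mixing conjecture \cite{Br} is false, as Bou-Rabee and
Cooperman \cite{BC} have recently shown. Their flow reaches the scale
$e^{-n}$ at a $W^{1,1}$ cost of order $n/\log n$, which is too large for
our argument. We therefore include a construction of cost $n^{5/6}$,
with no attempt to optimize the exponent. It rests on their idea that
the shears performed at small scales can be reused at larger ones.

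Our counterexamples are built for the purpose, and they are not
Hamiltonian. We do not know whether the same phenomenon occurs in the
classical models of statistical mechanics.

The plan is as follows. Section~\ref{snot} fixes the notation.
Section~\ref{sce} contains the proofs of Theorems~\ref{main3},
\ref{main1}(a) and \ref{main2}(a), and Section~\ref{sflow} deals with
flows. The counterexamples are in Section~\ref{sfail}. All the
finite-dimensional estimates and constructions are collected in
Section~\ref{sfin}.

\section{Main notation and preliminary results}\label{snot}

\noindent{\bf The continuity equation.} We write $\Cyl$ for the
functions of finitely many coordinates which are bounded together with
all their derivatives. A \emph{bounded solution} of \eqref{ce} is a
measurable family $(u_t)_{t\in[0,T]}$, bounded in $L^\infty(\g)$, such
that
$$
\int u_t\phi\,d\g=\int u_0\phi\,d\g+\int_0^t\!\!\int
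u_s\,b_s\cdot\n\phi\,d\g\,ds\qquad\forall\phi\in\Cyl,\ \forall t\in[0,T].
$$
Such a family is weakly$^*$ continuous. On $\Z^d$ we use the sup norm.
The letters $C,\,c$ denote positive constants which may change from line
to line.

\smallskip\noindent{\bf Projections.} Weak partial derivatives are
understood in the sense of local absolute continuity along almost every
coordinate line. The operator $\E_N$ integrates out the variables
outside $I_N$, so it commutes with $\p_k$ for $k\in I_N$. If $b$ is
divergence-free, so is the field $(\E_Nb^i)_{i\in I_N}$ on $\R^{I_N}$.

\smallskip\noindent{\bf Weighted Ornstein--Uhlenbeck semigroup.} On
functions of finitely many coordinates we set
$$
\mathcal L=\sum_iw_i^{-2}(\p_i^2-x_i\p_i),\qquad T_s=e^{s\mathcal L},
\qquad\Gamma f=\Bigl(\sum_iw_i^{-2}(\p_if)^2\Bigr)^{1/2}.
$$
The Markov operators $T_s$ are self-adjoint in $L^2(\g)$, commute with
$\E_N$, and map bounded functions into $\Cyl$ for $s>0$. From
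$\p_iT_s=e^{-s/w_i^2}T_s\p_i$ and
$T_s(f^2)-(T_sf)^2=2\int_0^sT_r(\Gamma T_{s-r}f)^2\,dr$ we get
\begin{equation}\label{grad}
(\Gamma T_sf)^2\leq T_s(\Gamma f)^2,\qquad
\Gamma T_sf\leq(2s)^{-1/2}\|f\|_\infty.
\end{equation}

\smallskip\noindent{\bf Superposition principle.} We use the following
result \cite[Theorem~7.1]{AT}.

\begin{theorem}\label{tsup}
Let $\mu_t$, $t\in[0,T]$, be probability measures on $E$ with
$\int_0^T\!\int|b^i_t|\,d\mu_t\,dt<\infty$ for all $i$. Assume that
$\int\phi\,d\mu_t=\int\phi\,d\mu_0+\int_0^t\!\int
b_s\cdot\n\phi\,d\mu_s\,ds$ for all $t$ and all $\phi\in\Cyl$. Then
there is a probability measure on $C([0,T];\R)^I$, concentrated on
trajectories of $b$, whose marginal at each time $t$ is $\mu_t$.
\end{theorem}

\section{Well posedness of the continuity equation}\label{sce}

We need two estimates in $\R^n$, proved in Section~\ref{scomm}. Their
constants depend neither on $n$ nor on the weights. Set
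$\kappa(\rho)=\rho^{1/2}$ on $(0,1]$, $\kappa(\rho)=(2-\rho)^{-1/2}$ on
$(1,2)$, and $\kappa=0$ elsewhere. Then
$\int_0^\infty\kappa(\rho)\,d\rho/\rho\leq4$.

\begin{proposition}[Commutator estimate]\label{pcomm}
Let $a$ be a divergence-free field on $(\R^n,\g)$ with
$a^i,\,\p_ka^i\in L^1(\g)$, and let $\lambda$ be a function such that
$|\sum_{i,k}w_i^2\p_ka^ih_ih_k|\leq\lambda\sum_iw_i^2h_i^2$ for all $h$.
Then, for $v\in L^\infty(\g)$ and $s>0$,
$$
\Bigl|\int v\,a\cdot\n T_{2s}v\,d\g\Bigr|\leq
\int_0^\infty\kappa(r/s)\int\lambda\,(\Gamma T_rv)^2\,d\g\,dr.
$$
\end{proposition}

\begin{proposition}[Square function estimate]\label{psq}
For $q\in(1,\infty)$, $v\in L^\infty(\g)$ and $f\geq0$ we have
$$
\int_0^\infty\!\!\int f\,(\Gamma T_rv)^2\,d\g\,dr\leq
C_q\|f\|_{L^q(\g)}\|v\|^2_\infty.
$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main3}]
Let $u$ be a solution with $u_0=0$ and $|u|\leq1$. Fix $N$ and $s>0$,
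and set $v_t=\E_Nu_t$. For $t'<t$ the function $T_{2s}(v_t+v_{t'})$
belongs to $\Cyl$, hence
$$
\|T_sv_t\|_2^2-\|T_sv_{t'}\|_2^2=\int(u_t-u_{t'})T_{2s}(v_t+v_{t'})\,d\g
=\int_{t'}^t\!\int u_\tau b_\tau\cdot\n T_{2s}(v_t+v_{t'})\,d\g\,d\tau.
$$
Since $\n T_{2s}v_t(x)$ is bounded, and continuous in $t$ for every $x$,
summing over finer and finer partitions gives
$$
\|T_sv_t\|_2^2=2\int_0^t\!\!\int u_\tau\,b_\tau\cdot\n
T_{2s}v_\tau\,d\g\,d\tau.
$$
Only the components with $i\in I_N$ appear here. By \eqref{grad},
replacing them with $\E_Nb^i$ causes an error of at most
$\e_Ns^{-1/2}$. After this replacement we may also replace $u_\tau$ by
$v_\tau$, and apply Proposition~\ref{pcomm} with
$\lambda=\Lambda_N\E_Ng_\tau$.

Let $g^*=\sup_N\E_Ng$. By Doob's inequality,
$g^*\in L^1\bigl((0,T);L^q(\g)\bigr)$. If $M\geq N$, Jensen's inequality
gives $(\Gamma T_rv_\tau)^2\leq\E_N(\Gamma T_r\E_Mu_\tau)^2$. Therefore
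$$
\|T_s\E_Nu_t\|_2^2\leq\frac{\e_N}{\sqrt s}+2\Lambda_N
\int_0^T\!\!\int_0^\infty\kappa(r/s)\int g^*_\tau\,
(\Gamma T_r\E_Mu_\tau)^2\,d\g\,dr\,d\tau.
$$
The left hand side is nonincreasing in $s$. We divide by $\Lambda_N$,
integrate over $s\in(e^{-N-1},e^{-N})$ with respect to $ds/s$, and sum
over $N\leq M$. By (i) and Proposition~\ref{psq},
$$
\sum_{N\leq M}\frac1{\Lambda_N}\|T_{e^{-N}}\E_Nu_t\|_2^2\leq
C\sum_Ne^{-N/2}+8C_q\int_0^T\|g^*_\tau\|_{L^q(\g)}\,d\tau,
$$
and the right hand side does not depend on $M$. Since
$\sum1/\Lambda_N=\infty$, we get
$\liminf_N\|T_{e^{-N}}\E_Nu_t\|_2=0$. For fixed $N_0$ and $N\geq N_0$,
$$
\|T_{e^{-N}}\E_Nu_t\|_2\geq\|T_{e^{-N}}\E_{N_0}u_t\|_2
\longrightarrow\|\E_{N_0}u_t\|_2.
$$
Thus $\E_{N_0}u_t=0$ for all $N_0$, that is, $u_t=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}(a)]
Let $\Lambda(r)=(2+r)\log(2+r)$. Our assumption on $p$ gives
\begin{equation}\label{osgood}
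\sum_{i\in\Z^d}\Lambda(|i|)^{-p}<\infty,\qquad\text{while}\qquad
\sum_N\frac1{\Lambda(N)}=\infty.
\end{equation}
Bounding the supremum by the $\ell^p$ norm, we see that
$g:=\sup_i|\n b^i|/\Lambda(|i|)$ belongs to
$L^1\bigl((0,T);L^p(\g)\bigr)$. Take $w_i=e^{-2|i|}$ and
$I_N=\{|i|\leq N\}$. The weights of interacting sites are comparable, so
(ii) holds with $\Lambda_N=C\Lambda(N)$. Since $\E_Nb^i=b^i$ for
$|i|\leq N-R$, we have $\e_N\leq CN^{d-1}e^{-2N}$, and (i) holds too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}(a)]
Take $w_i=(1+|i|)^{-d}$ and $I_N=\{|i|\leq n\}$ with
$n=\lceil e^{2N}\rceil$. The Gaussian Poincar\'e inequality in the
variables outside $I_N$ gives
$\|b^i_t-\E_Nb^i_t\|_2^2\leq C(1+n-|i|)^{d-2\nu}$ for $i\in I_N$.
Treating $|i|\leq n/2$ and $|i|>n/2$ separately we obtain
$\e_N^2\leq Cn^{-d}$, hence (i).

The function $g=\sup_ig_i/\log(2+|i|)$ satisfies
$\g(\{g_t>\lambda\})\leq C\sum_i(2+|i|)^{-c\lambda}$, so it is bounded
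in $L^2(\g)$ uniformly in $t$. Moreover $w_i/w_k\leq(1+|i-k|)^d$, and
$(1+|k|)^{d-\nu}$ is summable. Young's convolution inequality then gives
(ii) with $\Lambda_N=CN$.
\end{proof}

\section{Existence, uniqueness and stability of the flow}\label{sflow}

\subsection{Flows preserving the Gaussian measure}

The passage from the continuity equation to the flow follows \cite{A}
and \cite{AF}.

\begin{proposition}\label{pflow}
Let $b$ be divergence-free and well posed.
\begin{itemize}
\item[(i)] There is a regular flow $X$ of $b$. It is unique up to a
$\g$-negligible set of initial points, and it preserves $\g$.
\item[(ii)] Let $X^n$ be $\g$-preserving regular flows of fields $b_n$
such that $b_n^i\to b^i$ in $L^1\bigl((0,T);L^1(\g)\bigr)$ for all $i$.
Then $X^n_i(t,\cdot)\to X_i(t,\cdot)$ in measure, for all $i$ and $t$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $\eta$ be a probability measure on trajectories whose marginals
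are at most $C\g$. For every bounded Borel $F$, the marginals of $F\eta$
have the form $u_t\g$, with $u$ a bounded solution of \eqref{ce}. Given
$t$ and $\phi\in\Cyl$, choose
$F=\phi(\omega(t))-\E_\eta[\phi(\omega(t))\,|\,\omega(0)]$. Then
$u_0=0$, hence $\int F^2\,d\eta=\int u_t\phi\,d\g=0$. Letting $t$ and
$\phi$ vary in suitable countable sets, we see that under $\eta$ the
path is a Borel function of its starting point. Existence follows by
applying this to the measure given by Theorem~\ref{tsup} for
$\mu_t=\g$. Uniqueness follows by applying it to the average of the laws
of two regular flows.

(ii) For $f\in L^\infty(\g)$ write $X^n(t,\cdot)_\#(f\g)=u^n_t\g$. The
$u^n$ solve the continuity equations of the $b_n$, and they are bounded
and weakly$^*$ equicontinuous. Every limit point solves \eqref{ce} with
initial datum $f$. By uniqueness,
$\phi(X^n(t,\cdot))\to\phi(X(t,\cdot))$ weakly in $L^2(\g)$ for all
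$\phi\in\Cyl$. All these functions have the same norm, so the
convergence is strong.
\end{proof}

\begin{remark}\label{rrandom}{\rm
Let $b$ be divergence-free, and let $u\neq0$ be a solution with $u_0=0$
and $|u|\leq1$. Theorem~\ref{tsup}, applied to $(1\pm u_t)\g$, gives two
different measures on trajectories with the same initial law. Their
average has all marginals equal to $\g$, and is not induced by a map. If
in addition $b$ is autonomous and $b^i\in L^2(\g)$, then the Liouville
operator $b\cdot\n$ is not essentially skew-adjoint on $\Cyl$, since
this property would give uniqueness in $L^2(\g)$. This applies to the
example of Theorem~\ref{main1}(b) when $d\geq3$, and to that of
Theorem~\ref{main2}(b).}
\end{remark}

\subsection{An extension to non-Gaussian states}

Here $b$ has range $R$, and nothing is assumed on its divergence. We
call a probability measure on trajectories \emph{locally regular} if the
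law of $(\omega_k(t))_{|k-i|\leq R}$ is at most $C$ times the standard
Gaussian, with $C$ independent of $i$ and $t$. The law of the whole
configuration may be singular with respect to $\g$.

\begin{theorem}\label{tgibbs}
Assume \eqref{w1p} with $p\geq d$ and $p>1$. Two locally regular
measures with the same initial law coincide, and under them the
trajectory is a function of its starting point.
\end{theorem}

\begin{proof}
We argue in the spirit of \cite{CDL} and \cite{LL}. For $p>1$ and
$f\in W^{1,p}(\R^n,\g)$ there is $G$, with
$\|G\|_{L^p(\g)}\leq C\|f\|_{W^{1,p}(\g)}$, such that
$$
|f(x)-f(x')|\leq\min\{1,|x-x'|\}\bigl(G(x)+G(x')\bigr)
$$
for $x,\,x'$ outside a negligible set (see \cite{ABT}; adding $|f|$ to
$G$ accounts for the truncation). Let $G_i(t,\cdot)$ correspond to
$b^i_t$.

Couple the two measures so that the paths $\omega,\,\omega'$ have the
same starting point, and are conditionally independent given that point.
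By local regularity and \eqref{osgood}, the function
$$
\bar G(t)=\sup_i\frac{G_i(t,\omega(t))+G_i(t,\omega'(t))}{\Lambda(|i|)}
$$
is almost surely integrable in $(0,T)$. The function
$\rho(t)=\sup_ie^{-|i|}\min\{1,|\omega_i(t)-\omega'_i(t)|\}$ is
continuous and vanishes at $0$. Distinguishing between $|i|>N$ and
$|i|\leq N$ we get, for $t'<t$,
$$
\rho(t)\leq\max\Bigl\{e^{-N-1},\ \rho(t')+C\Lambda(N)\int_{t'}^t\bar
G\rho\,ds\Bigr\}.
$$
Suppose that $\rho\not\equiv0$, and for large $N$ let $t_N$ be the first
time at which $\rho=e^{-N}$. Then
$\int_{t_{N+1}}^{t_N}\bar G\,ds\geq c/\Lambda(N)$, which contradicts the
integrability of $\bar G$. So $\omega=\omega'$ almost surely, and both
claims follow.
\end{proof}

For instance, let $\mu$ be a Gibbs state of an anharmonic crystal whose
local marginals satisfy such a bound (after a rescaling, the variance of
the Gaussian is immaterial), and let the forces satisfy \eqref{w1p} with
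$p\geq d$, $p>1$. Since $\mu$ is a stationary solution of the continuity
equation, Theorems~\ref{tsup} and \ref{tgibbs} give a unique
$\mu$-preserving flow.

\section{Failure of uniqueness}\label{sfail}

\subsection{Amplifiers}

We identify $\C$ with $\R^2$, endowed with the standard Gaussian. We
shall repeatedly use the following fact. An infinitesimal rotation of
some variables is divergence-free if its coefficients depend only on the
other variables, and it remains so when multiplied by a function which
it leaves invariant. Set
$$
\mathcal G=\{y\in\C^4:\ 1\leq|y^l|\leq2\text{ for }l=1,\dots,4,\ \
{\rm Im}\,y^4<0\},\qquad\theta_1=\arg y^1,\quad\theta_2=\arg y^2.
$$

\begin{definition}[Amplifiers]\label{damp}
An {\em amplifier of order $n$} is a smooth divergence-free field
$V(s,y)$ on $\C^4$, tangent to the spheres $|y|={\rm const}$ and
compactly supported in $(0,1)\times\{|y|<5\}$, whose time one map $\Psi$
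has the following properties on $\mathcal G$. First,
$1\leq|\Psi^1|\leq2$. Second, if we view $\Psi^1$ as a function of
$(\theta_1,\theta_2)$, keeping $|y^1|,\,|y^2|,\,y^3,\,y^4$ fixed, its
Fourier coefficients satisfy
\begin{equation}\label{high}
\sum_{k\in\Z^2,\ |k_1|\geq e^n}|\widehat{\Psi^1}(k)|^2\geq c_0.
\end{equation}
\end{definition}

The next result is proved in Sections~\ref{slip} and \ref{sbv}.

\begin{proposition}\label{pamp}
There are absolute constants $c_0,\,C>0$ such that, for every integer
$n\geq1$, there exist:
\begin{itemize}
\item[(i)] an amplifier of order $n$ with $|V|+|\n_{s,y}V|\leq Cn$;
\item[(ii)] an amplifier of order $n$ with
$\int_0^1\|V(s,\cdot)\|_{W^{1,1}(\g)}\,ds\leq Cn^{5/6}$.
\end{itemize}
\end{proposition}

\subsection{The vector field}

We treat Theorems~\ref{main1}(b), \ref{main1}(c) and \ref{main2}(b)
together, and call them cases (B), (C) and (L). At each site the
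variables are
$$
z\in\C,\qquad y\in\C^4,\qquad\alpha,\,\beta,\,\zeta\in\C,\qquad\xi\in\R,
$$
so that $m=17$. The variable $z$ carries the signal, $y$ is a register
and $\zeta$ is a clock, while $\alpha,\,\beta,\,\xi$ do not move. The
linear part of the field is
\begin{equation}\label{lin}
\dot z_i=\ii\sum_kJ(i-k)z_k,\qquad\dot\zeta_i=\ii\zeta_i.
\end{equation}
In cases (B) and (C), $J$ is the characteristic function of the $2d$
neighbours of the origin. In case (L), $J(k)=(1+|k|)^{-\nu}$.

For $j\geq2$ we set
$$
\tau_j=j^{-2},\qquad t_j=5\sum_{l>j}\tau_l,\qquad
L_j=\bigl\lceil e^{(r_j+2)^2/(2d)}\bigr\rceil,\qquad
n_j=\lceil j^2\ell_j\rceil,
$$
where
$$
r_j=j,\quad\ell_j=L_{j+1}\log L_{j+1}\quad\text{in (B), (C);}\qquad
r_j=2^j,\quad\ell_j=\log L_{j+1}\quad\text{in (L).}
$$
Let $V_j$ be an amplifier of order $n_j$, taken from
Proposition~\ref{pamp}(i) in cases (B), (L) and from (ii) in case (C).
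Fix smooth functions $\sigma,\,\psi$ with values in $[0,1]$, compactly
supported in $(0,1)$ and $(\frac12,3)$, and equal to $1$ on
$[\frac13,\frac23]$ and $[1,2]$ respectively. Put
$$
\chi_j=\sigma(\xi-r_j)\,\psi(|\alpha|)\psi(|\beta|)\psi(|\zeta|),\qquad
s=\begin{cases}(\arg\zeta)/\tau_j&\text{in (B), (L)},\\
(t-t_j)/\tau_j&\text{in (C)},\end{cases}
$$
with $\arg\zeta\in(-\pi,\pi]$. The one-site field $B_j$ is the sum of
three fields, which act one after the other:
\begin{align*}
\text{(reading)}\quad&\dot y^1=\chi_j\tau_j^{-1}\sigma(s)\,\psi(|y^1|)\,
{\rm Re}(\bar\alpha z)\,\ii y^1,\\
\text{(amplifying)}\quad&\dot y=\chi_j\tau_j^{-1}V_j(s-1,y),\\
\text{(writing)}\quad&\dot z=\ii\chi_j\sigma(s-3)\,\beta y^1,\qquad
\dot y^1=\ii\chi_j\sigma(s-3)\,\bar\beta z.
\end{align*}
We define $b$ by adding $\sum_{j\geq2}B_j$ to \eqref{lin} at every site.
The $B_j$ have disjoint supports in $\xi$, so their sum is smooth. All
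the terms are divergence-free, and $b$ is translation invariant. It is
autonomous in cases (B) and (L).

Let us check the integrability. In cases (B) and (L),
$$
|B_j|+|\n B_j|\leq Cj^4(n_j+|z|+|y|)\,{\bf 1}_{\{r_j<\xi<r_j+1\}}.
$$
In case (B) we have $n_j=\exp\bigl(j^2/(2d)+O(j)\bigr)$. Thus
$\sum_je^{-j^2/2}(j^4n_j)^p<\infty$, and \eqref{w1p} holds, for every
$p<d$. In case (L) we have $n_j\leq Cj^2r_j^2$, so that
$|\n B_j|\leq C(j^8r_j^2+|z|^2+|y|^2)$. Since $r_j=2^j$, the series
$\sum_j\exp\bigl(C(j^8r_j^2)^\vartheta-r_j^2/2\bigr)$ converges for
$\vartheta<1$, as required. In case (C) the field $B_j$ is active for a
time $4\tau_j$, and
$$
\int\|B_j\|_{W^{1,1}(\g)}\,dt\leq Ce^{-j^2/2}n_j^{5/6}
=\exp\bigl(-j^2/12+O(j)\bigr),
$$
which is summable.

\subsection{Proof of Theorems~\ref{main1}(b), \ref{main1}(c) and
\ref{main2}(b)}

We fix a large $j_0$ and work in the time interval $[0,t_{j_0-1}]$,
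which is as short as we wish. Constants do not depend on $j_0$, nor on
the integer $j_1>j_0$ introduced below. Probabilities refer to the
initial datum $x$, distributed according to $\g$.

\smallskip\noindent{\bf Step 1.} (Two solutions in a large box.) We say
that a site has \emph{level} $j$ if $r_j<\xi<r_j+1$. At such a site
$\chi_j$ is constant in time, and the three fields act as if
$s=(t-t^*)/\tau_j$, where $t^*=-\arg\zeta(0)$ in cases (B), (L) and
$t^*=t_j$ in case (C). We call $t^*+3\tau_j$ the \emph{writing time} of
the site. A site of level $j$ is \emph{good} if initially
$$
\xi-r_j\in[\tfrac13,\tfrac23],\qquad|\alpha|,\,|\beta|,\,|\zeta|\in[1,2],
\qquad y\in\mathcal G,\qquad t^*\in[t_j,t_j+\tau_j/2].
$$
A given site is good of level $j\geq j_0$ with probability at least
$cj^{-2}e^{-(r_j+1)^2/2}$. So the number of such sites in
$Q_j=\{|i|\leq L_j\}$ is binomial with mean at least $cj^{-2}e^{j}$. Let
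$\Omega$ be the event that this number is at least $j$ for every
$j\geq j_0$. By Chebyshev's inequality, $\PP(\Omega)\geq3/4$ if $j_0$ is
large. On $\Omega$ we let $S_j$ consist of the first $j$ of these sites,
in a fixed enumeration of $\Z^d$.

Given $j_1>j_0$, we freeze the sites outside $Q_{j_1}$ and restrict the
sum in \eqref{lin} to $Q_{j_1}$. The resulting finite-dimensional field
is smooth, divergence-free and tangent to spheres, so it has a
$\g$-preserving flow $X^{j_1}$. Let $\Theta_{j_1}$ be the map which, on
$\Omega$, changes the sign of $\beta$ at the first site $k^*$ of
$S_{j_1}$, and is the identity outside $\Omega$. This map preserves
$\g$. We compare the solutions starting from $x$ and from
$x'=\Theta_{j_1}x$, and use primes for the second one.

\smallskip\noindent{\bf Step 2.} (The order of dependence.) From now on
we condition on all the initial data except the four angles
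$$
\theta_1,\qquad\theta_2,\qquad\arg\alpha,\qquad\varphi:=\arg\beta
$$
at each site of $Q_{j_1}$. These angles remain independent and uniform.
The event $\Omega$, the sets $S_j$ and the writing times are determined
by the conditioning, and we assume that $\Omega$ holds. We order the
sites of $Q_{j_1}$ which have a level and a writing time less than
$t_{j_0-1}$ by increasing writing time, breaking ties arbitrarily. We
denote by $\F_{k-}$ the $\sigma$-algebra generated by the angles of the
sites which precede $k$.

Let $q_k$ be the value of $y^1_k$ at the writing time of $k$, or at time
$0$ if the writing time is negative. Set
$\tilde y_k=e^{\ii\varphi_k}q_k$ up to that time, and
$\tilde y_k=e^{\ii\varphi_k}y^1_k$ afterwards. Then
\begin{equation}\label{linsys}
\dot z_k=\ii\sum_{l\in Q_{j_1}}J(k-l)z_l+\ii\rho_k(t)\tilde y_k,\qquad
\dot{\tilde y}_k=\ii\rho_k(t)z_k.
\end{equation}
Here $\rho_k=\chi_j|\beta_k|\sigma(s-3)\in[0,3]$ at an ordered site of
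level $j$, and $\rho_k=0$ at the other sites. These coefficients do not
depend on the four angles, they are the same for both solutions, and
$\rho_k$ vanishes before the writing time of $k$.

At a site $i$ of level $j$, reading rotates $y^1$ by the angle
$\chi_j\psi(|y^1|){\rm Re}(\bar\alpha Z_i)$, where
$$
Z_i=\tau_j^{-1}\int_{t>0}\sigma(s)z_i(t)\,dt.
$$
Hence $q_i$ is a function of $Z_i$ and of the angles
$\theta_1,\,\theta_2,\,\arg\alpha$ at $i$. By \eqref{linsys}, $Z_i$ is
an affine function of the values $e^{\ii\varphi_k}q_k$ of the sites
which precede $i$. By induction, $Z_i$ and $Z'_i$ are
$\F_{i-}$-measurable, and
\begin{equation}\label{sum}
Z_i-Z'_i=\sum_{k\text{ precedes }i}K_{ik}\,e^{\ii\varphi_k}D_k
\end{equation}
with deterministic coefficients $K_{ik}$. Here $D_k=q_k-q'_k$ for
$k\neq k^*$. Since $D_k=0$ for all $k$ preceding $k^*$, we have
$q'_{k^*}=q_{k^*}$ and $D_{k^*}=2q_{k^*}$. The essential point is that
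$\varphi_k$ is independent of the pair formed by $D_k$ and $\F_{k-}$.

Reading and amplifying preserve $|y|$. Reading acts only if $|y^1|<3$,
and amplifying only if $|y|<5$. Therefore $|D_k|\leq10$. The matrix of
\eqref{linsys} has bounded row sums, so $\sum_k|K_{ik}|\leq C$. Thus all
partial sums in \eqref{sum} are bounded by a constant $C_2\geq1$.

\smallskip\noindent{\bf Step 3.} (Transmission.) We claim that
\begin{equation}\label{trans}
|K_{ik}|\geq e^{-C\ell_j}\qquad\text{for }i\in S_j,\ k\in S_{j+1},\
j_0\leq j<j_1.
\end{equation}
Write \eqref{linsys} as $\dot Y=\ii A(t)Y$, where $A$ has nonnegative
entries, and let $U(t,t')$ be its propagator. From
$U(t,0)=1+\ii\int_0^tU(t,t')A(t')\,dt'$ we get
$$
K_{ik}=\ii\,\tau_j^{-1}\int\sigma\Bigl(\frac{t-t_i^*}{\tau_j}\Bigr)
\int_0^t\rho_k(t')\,U(t,t')_{ik}\,dt'\,dt,
$$
where $U_{ik}$ is the entry from $z_k$ to $z_i$. We expand $U_{ik}$ in
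its Dyson series, with $h=t-t'$.

In cases (B) and (C), let $m_1,\dots,m_d$ be the absolute values of the
coordinates of $i-k$. The shortest paths from $k$ to $i$ stay in the
box, so the first nonzero term is $\ii^{m_1+\dots+m_d}\Pi(h)$, with
$\Pi(h)=\prod_lh^{m_l}/m_l!$. Entry by entry, $A(t)$ is at most the
adjacency matrix of $\Z^d\times\{0,1\}$ with weight $3$ in the last
direction. So the moduli of all the terms add up to at most
$$
\cosh(3h)\prod_{l=1}^d\sum_{r\geq0}\frac{h^{m_l+2r}}{r!\,(m_l+r)!}
\leq\cosh(3h)\,e^{dh^2}\,\Pi(h).
$$
In case (L) the first term is $\ii\Pi(h)$, with $\Pi(h)=hJ(i-k)$. Since
$J*J\leq CJ$, the term of order $r$ is at most $(Ch)^rJ(i-k)/r!$.

In all cases, if $j_0$ is large, $U(t,t')_{ik}$ differs from a fixed
power of $\ii$ times $\Pi(h)$ by at most $\Pi(h)/2$. The site $k$ stops
writing by the time $t_j-\tau_{j+1}/2$, and $i$ does not start reading
before $t_j$. So $h\geq\tau_{j+1}/2$, and
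$|K_{ik}|\geq\frac1{18}\tau_{j+1}\Pi(\tau_{j+1}/2)$. Since
$|i-k|\leq2L_{j+1}$ and $\tau_{j+1}\geq1/L_{j+1}$, this gives
\eqref{trans}.

\smallskip\noindent{\bf Step 4.} (Amplification.) There is
$c_1\in(0,1)$ such that, for $i\in S_j$ and $j_0\leq j<j_1$,
\begin{equation}\label{ampl}
\PP\bigl(|D_i|\geq c_1\,\big|\,\F_{i-}\bigr)\geq c_1
\qquad\text{on the event }O_i:=\{|Z_i-Z'_i|\geq e^{-n_j}\}.
\end{equation}
Indeed, at a good site
$q_i=\Psi^1\bigl(\theta_1+{\rm Re}(\bar\alpha Z_i),\theta_2\bigr)$, and
similarly for $q'_i$. Put $\lambda=|\alpha||Z_i-Z'_i|$. Averaging first
in $(\theta_1,\theta_2)$ and then in $\arg\alpha$, we find
$$
\E\bigl[|D_i|^2\,\big|\,\F_{i-}\bigr]=2\sum_{k\in\Z^2}
|\widehat{\Psi^1}(k)|^2\Bigl(1-\frac1{2\pi}\int_0^{2\pi}
\cos(k_1\lambda\cos\theta)\,d\theta\Bigr).
$$
The last average is the Bessel function of order zero at $k_1\lambda$,
which is less than $4/5$ when $|k_1|\lambda\geq1$. By \eqref{high}, the
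conditional expectation is at least $2c_0/5$ on $O_i$. As $|D_i|\leq4$,
\eqref{ampl} follows.

\smallskip\noindent{\bf Step 5.} (Absence of cancellations.) Let $W_j$
be the event that $|D_k|\geq c_1$ for some $k\in S_j$. We claim that
\begin{equation}\label{nocanc}
\PP(W_{j+1}\setminus O_i)\leq Cj^{-2}\qquad\text{for }i\in S_j,\
j_0\leq j<j_1.
\end{equation}
For $k\in S_{j+1}$, let $W^k$ be the event that $k$ is the first site of
$S_{j+1}$, in the order of Step 2, with $|D_k|\geq c_1$. This event does
not involve $\varphi_k$, nor the angles of the later sites. Recall that
$$
\frac1{2\pi}\int_0^{2\pi}\log|a+e^{\ii\varphi}a'|\,d\varphi
=\log\max\{|a|,|a'|\}.
$$
Starting from the last term of \eqref{sum}, we use this formula to
remove the terms which come after $k$, one at a time. We then use it
once more, to keep only the term $k$. This is legitimate because all the
logarithms are bounded from above. With \eqref{trans} we obtain
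$$
\E\bigl[{\bf 1}_{W^k}\log|Z_i-Z'_i|\bigr]\geq
\E\bigl[{\bf 1}_{W^k}\log|K_{ik}D_k|\bigr]\geq-C\ell_j\,\PP(W^k).
$$
Summing over $k$, the nonnegative variable
${\bf 1}_{W_{j+1}}\log(C_2/|Z_i-Z'_i|)$ has expectation at most
$C\ell_j$. It exceeds $n_j\geq j^2\ell_j$ on $W_{j+1}\setminus O_i$, and
\eqref{nocanc} follows.

\smallskip\noindent{\bf Step 6.} (Conclusion.) Let $N_j$ be the number
of $i\in S_j$ for which $O_i$ occurs. By \eqref{nocanc} and Markov's
inequality, $\PP(W_{j+1}\cap\{N_j<j/2\})\leq Cj^{-2}$. By \eqref{ampl}
and successive conditioning,
$$
\E\prod_{i\in S_j}{\bf 1}_{\{|D_i|<c_1\}}(1-c_1)^{-{\bf 1}_{O_i}}\leq1,
$$
so that $\PP(\{N_j\geq j/2\}\setminus W_j)\leq(1-c_1)^{j/2}$. The event
$W_{j_1}$ is certain, because $|D_{k^*}|\geq2$. Therefore, if $j_0$ is
large,
$$
\PP(W_{j_0})\geq1-\sum_{j\geq j_0}\bigl(Cj^{-2}+(1-c_1)^{j/2}\bigr)
\geq\frac34.
$$
At the time $\bar t=t_{j_0}+3\tau_{j_0}$ every site of $S_{j_0}$ has
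finished amplifying and has not started writing, so $y^1_i=q_i$.
Removing the conditioning, we have proved that for every $j_1>j_0$
\begin{equation}\label{gap}
\g\Bigl(\Bigl\{x:\ \max_{i\in Q_{j_0}}\bigl|X^{j_1}_i(\bar t,x)-
X^{j_1}_i(\bar t,\Theta_{j_1}x)\bigr|\geq c_1\Bigr\}\Bigr)\geq\frac12.
\end{equation}

Suppose that $b$ is well posed, and let $j_1\to\infty$. The truncated
fields converge to $b$ componentwise in
$L^1\bigl((0,T);L^1(\g)\bigr)$. By Proposition~\ref{pflow},
$X^{j_1}_i(\bar t,\cdot)\to X_i(\bar t,\cdot)$ in measure. The maps
$\Theta_{j_1}$ preserve $\g$, and they change any given coordinate with
a probability which tends to $0$. Approximating with cylindrical
functions, we see that $f\circ\Theta_{j_1}\to f$ in measure for every
Borel $f$. So both terms in \eqref{gap} converge in measure to
$X_i(\bar t,x)$, a contradiction. \qed

\section{Finite-dimensional estimates}\label{sfin}

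\subsection{Commutator and square function estimates}\label{scomm}

\begin{proof}[Proof of Proposition~\ref{pcomm}]
For $0<r\leq s$ put $f=T_rv$, $f'=T_{2s-r}v$ and
$\Phi(r)=\int f\,a\cdot\n f'\,d\g$. Then $\Phi(s)=0$, because $a$ is
divergence-free, and $\Phi(0+)$ is the quantity to be estimated. The
inequality $\int|x_k||a^i|\,d\g\leq C\int(|a^i|+|\p_ka^i|)\,d\g$
justifies the following integrations by parts:
\begin{align*}
\frac{d\Phi}{dr}&=\int\bigl(\mathcal Lf\;a\cdot\n f'+\mathcal Lf'\;
a\cdot\n f\bigr)\,d\g\\
&=-\sum_{i,k}w_k^{-2}\int\p_ka^i\,(\p_kf\,\p_if'+\p_kf'\,\p_if)\,d\g
-\int a\cdot\n\Bigl(\sum_kw_k^{-2}\p_kf\,\p_kf'\Bigr)d\g.
\end{align*}
The last integral vanishes. We polarize the assumption on $\p_ka^i$ and
apply it to the vectors $(w_k^{-2}\p_kf)$ and $(w_k^{-2}\p_kf')$. This
gives
$$
\Bigl|\frac{d\Phi}{dr}\Bigr|\leq2\int\lambda\,\Gamma f\,\Gamma f'\,d\g
\leq\int\lambda\Bigl[(r/s)^{1/2}(\Gamma T_rv)^2+
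(r/s)^{-1/2}(\Gamma T_{2s-r}v)^2\Bigr]d\g.
$$
It remains to integrate over $r\in(0,s)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{psq}]
This is the classical martingale proof of the Littlewood--Paley--Stein
inequality. Let $Y$ be the stationary diffusion generated by
$\mathcal L$, and fix $S>0$. The martingale $M_t=T_{S-t}v(Y_t)$ is
bounded by $\|v\|_\infty$, and
$\langle M\rangle_S=2\int_0^S(\Gamma T_{S-t}v)^2(Y_t)\,dt$. By the
Markov property, the symmetry of $T_r$ and \eqref{grad},
$$
\E\bigl[f(Y_S)\langle M\rangle_S\bigr]=2\int_0^S\!\!\int
f\,T_r(\Gamma T_rv)^2\,d\g\,dr\geq\int_0^{2S}\!\!\int
f\,(\Gamma T_rv)^2\,d\g\,dr.
$$
By the H\"older and Burkholder--Davis--Gundy inequalities, the left hand
side is at most $C_q\|f\|_{L^q(\g)}\|v\|^2_\infty$. Let $S\to\infty$.
\end{proof}

\subsection{A Lipschitz amplifier}\label{slip}

We prove Proposition~\ref{pamp}(i) by realizing a hyperbolic
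automorphism of the torus of the angles $(\theta_1,\theta_2)$. Let
$\mathsf e:\C\to\C$ be smooth, with $\mathsf e(y)=y/|y|$ for $|y|\geq1$,
and let $V'$ be the field
$$
\dot y^1=-\tfrac\pi2\,\mathsf e(y^2)\,y^3,\qquad
\dot y^3=\tfrac\pi2\,\overline{\mathsf e(y^2)}\,y^1.
$$
Let $V''$ be a linear skew-Hermitian field whose time one map is
$(y^1,y^2,y^3)\mapsto(y^2,y^3,y^1)$. If $|y^2|\geq1$, the time one map
of $V'$ followed by that of $V''$ is
\begin{equation}\label{cycle}
(y^1,y^2,y^3)\mapsto\bigl(y^2,\ e^{-\ii\theta_2}y^1,\
-e^{\ii\theta_2}y^3\bigr).
\end{equation}
This map exchanges $|y^1|$ and $|y^2|$, and sends $(\theta_1,\theta_2)$
to $(\theta_2,\theta_1-\theta_2)$. After $n'$ iterations the first angle
is $k_1\theta_1+k_2\theta_2$, where $|k_1|$ is the $(n'-1)$-th Fibonacci
number. So $|k_1|\geq e^n$ for some $n'\leq Cn$.

Choose smooth functions $h',\,h''$ on $\C$, compactly supported in the
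open first and second quadrant respectively, with mean $1$ on each
circle $|y^4|=r$, $r\in[1,2]$. Let $V^0$ be the sum of
$\dot y^4=2\pi\ii y^4$, $h'(y^4)V'$ and $h''(y^4)V''$. On $\mathcal G$
its time one map fixes $y^4$ and acts as \eqref{cycle}. We take
$V=n'\phi_1(s)\phi_2(|y|)V^0$, where $\phi_1\in C_c^\infty(0,1)$ has
integral $1$, and $\phi_2$ is a cutoff equal to $1$ on $[0,4]$ and
supported in $[0,5)$. Then the sum in \eqref{high} is at least $1$, and
$|V|+|\n_{s,y}V|\leq Cn$. \qed

\subsection{An amplifier of sublinear cost in $W^{1,1}$}\label{sbv}

In this subsection $(x,y)$ is a point of the cylinder $\T\times\R$, with
$\T=\R/\Z$. A \emph{move} is a finite composition of flows of bounded,
piecewise affine, autonomous fields $\mathsf v$ whose Euclidean
divergence vanishes. Its \emph{cost} is
$\int|D\mathsf v|(\T\times\R)\,dt$. A \emph{layer} is a set
$\T\times[y_1,y_2]$, and \emph{dyadic} means of the form $2^{-l}$,
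$l\geq0$.

The \emph{slip} of length $\ell>0$ at height $y_0$ translates
$\{y>y_0\}$ by $(\ell,0)$, and costs $\ell$. The \emph{half-turn} of a
rectangle with sides $\ell_1,\,\ell_2$ costs at most
$C(\ell_1^2+\ell_2^2)$: for $[-1,1]^2$ use the stream function
$\min\{\max(|x|,|y|),1\}^2$, and in general rescale the axes. Two
rectangles with a common side can be exchanged, by translations, through
a half-turn of each followed by a half-turn of their union.

Now take two nonoverlapping squares of side $\ell$ in the same row or
column, whose centres are at distance $D$. Cut the gap between them into
rectangles of length at most $\ell$. Carry the first square across the
gap, exchange the squares, and carry the second one back. This exchanges
the squares, fixes everything else, and costs at most $C\ell D$.

\begin{lemma}[Exchange of layers]\label{llayer}
Let $\delta$ be dyadic and $\delta\leq D\leq1$. The layers of thickness
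$\delta$ with lower edges at $y_1$ and $y_1+D$ can be exchanged by
vertical translations, fixing everything else. The move takes place in
$\T\times[y_1,y_1+2D]$ and costs at most $C\sqrt{\delta D}$.
\end{lemma}

\begin{proof}
Let $4^k\delta\leq D<4^{k+1}\delta$. Suppose that a layer has been
rearranged into squares of side $2^l\delta$, resting on its lower edge,
with period $4^l\delta$. For $l=0$ this is the case. A bounded number of
exchanges within rows and columns assembles four consecutive squares
into one of side $2^{l+1}\delta$. Doing this in every period costs
$C2^l\delta$ in total. We perform these steps for $l<k$, identically for
the two layers; they do not interfere, since $2^k\delta\leq D$. We then
exchange the corresponding squares of side $2^k\delta$, at total cost
$C2^k\delta\cdot D/(4^k\delta)$, and undo the rearrangements. The whole
cost is at most $C2^k\delta\leq C\sqrt{\delta D}$.
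\end{proof}

For $v$ dyadic let $P_v(y)=\sgn\cos(\pi y/v)$. A \emph{$v$-band} is a
layer whose edges are multiples of $v$ and which carries the pattern
$P_v$; patterns are transported by the moves. The four quarters of a
$v$-band of thickness $v$ carry the signs $(+,+,-,-)$ or $(-,-,+,+)$,
and one exchange of layers turns them into $(+,-,-,+)$. Hence
\begin{equation}\label{direct}
\text{a $v$-band of thickness $H$ can be turned into a $v/2$-band at
cost $CH$.}
\end{equation}
The next lemma improves on the repeated use of \eqref{direct}. Fix an
integer $N\geq1$ and a power of two $K\geq4$. We say that a layer is
\emph{mixed} if its pattern depends only on $y$, and has mean zero on
each interval of a partition into intervals of length at most $2^{-N}$.

\begin{lemma}\label{lmix}
There is an absolute constant $C_1$ with the following property. Let
$\T\times[y_0,y_0+H]$ be a $v$-band with $K^2v\leq H<2K^2v$ and
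$H\leq\frac14$. Then there is a move which maps the band to itself and
leaves it mixed, fixes the region below it, and translates the region
above it by $(K^5H,0)$. The move consists of slips of total length
$K^5H$, at heights in $[y_0,y_0+H]$, and of moves taking place in
$\T\times[y_0,y_0+2H]$. Its cost is at most
$$
\Bigl(K^5+\frac{C_1}K\,(N+\log_2v)^+\Bigr)H.
$$
\end{lemma}

\begin{proof}
If $v\leq2^{-N}$, one slip at the upper edge suffices. Otherwise we
assume the statement for all smaller dyadic values of $v$. Put
$\lambda=Kv$ and $\delta=K^{-4}v$, so that $K^5\delta=\lambda$.

\smallskip\noindent{\bf Step 1.} (A reserve of slips.) We apply
\eqref{direct} $6\log_2K$ times to the top layer of thickness $v$, at
cost $Cv\log K$. This layer becomes a stack of $K^4$ bands of thickness
$\delta$, with parameter $K^{-6}v$, and the inductive assumption applies
to each of them. We call them the \emph{reserve}, and denote the rest of
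the band by $\T\times[a,a']$.

Let $y_1\in(a,a')$ be a multiple of $v/2$. Exchange the layer
$\T\times[y_1,y_1+\delta]$ with an unused band of the reserve, mix that
band in its new position by the inductive assumption, and exchange
again. Outside the band just mixed, the result is exactly the slip of
length $\lambda$ at height $y_1$. Apart from the cost of mixing the
reserve band, which has to be paid in any case, this slip has cost only
$C\sqrt{\delta H}\leq Cv/K$. We shall need fewer than $2K^2\leq K^4$
such slips, at a total extra cost of at most $CH/K$.

\smallskip\noindent{\bf Step 2.} (Halving the stripes.) Let
$y_-=a+v/2$ and $y_+=a'-v/2$. On $[-\lambda,\lambda]\times[y_-,y_+]$
consider the stream function
$$
\min\{\lambda-|x|,\ 4K(y-y_-),\ 4K(y_+-y)\},
$$
extended $2\lambda$-periodically in $x$, and by zero for other values of
$y$. We call its field the \emph{conveyor}. Except within distance $v/4$
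of $y_\pm$, the conveyor is $(0,\epsilon(x))$ in $\T\times[y_-,y_+]$,
where $\epsilon=\pm1$ in alternate columns of width $\lambda$. Its total
variation is at most $C(H+K\lambda)/\lambda$. So running it for a time
at most $v$ costs at most $CH/K$.

We run the conveyor for the time $v/2$. In $[a+2v,a'-2v]$ the pattern
becomes $\epsilon(x)\sgn\sin(\pi y/v)$. Next we use Step 1 to perform a
slip of length $\lambda$ at every odd multiple of $v/2$ in
$[a+v,a'-v]$. Each slip reverses $\epsilon$ above its height, so the
pattern is multiplied by $\pm P_v$, and becomes
$\pm\epsilon(x)\sgn\sin(2\pi y/v)$. Finally we run the conveyor for the
time $v/4$, backwards or forwards according to this sign. The pattern is
now $P_{v/2}$ in $[a+\frac94v,a'-\frac94v]$.

\smallskip\noindent{\bf Step 3.} (Repairing the ends.) Initially the
pattern is constant on $[y_-,y_-+v]$ and on $[y_+-v,y_+]$. The conveyor
runs for a total time $3v/4$, so only material from these two layers
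ever comes within distance $v/4$ of $y_\pm$ inside the conveyor. It
follows that, after Step 2, the pattern in $\T\times[a,a']$ is
$2\lambda$-periodic and constant on the cells of the grid of size
$\lambda\times v/4$.

The net flux of the pattern through the line $y=a+3v$ vanishes during
the first run of the conveyor, because $P_v$ is even about this line.
The same holds for the second run, as we see by reading it backwards
from $P_{v/2}$. So the pattern still has mean zero in
$\T\times[a,a+3v]$. We can therefore turn it into $P_{v/2}$ by a bounded
number of exchanges of adjacent cells in each period. This costs
$C\lambda^2$ per period, hence $C\lambda\leq CH/K$ in total. We treat
$\T\times[a'-3v,a']$ in the same way.

\smallskip\noindent{\bf Step 4.} (Induction.) Now $\T\times[a,a']$ is a
$v/2$-band of thickness at least $K^2v/2$. We split it into $v/2$-bands
with thickness in $[K^2v/2,K^2v)$. We mix these, and the unused bands of
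the reserve, by the inductive assumption. The horizontal translations
which this causes in the other bands are harmless, since their patterns
depend only on $y$.

The bands mixed by induction, here and in Step 2, partition the original
one, and their parameters are at most $v/2$. So the slips have total
length $K^5H$, and the total cost is at most
$$
\Bigl(K^5+\frac{C_1}K(N+\log_2v-1)\Bigr)H+\frac{CH}K,
$$
with $C$ independent of $C_1$. It suffices to take $C_1\geq C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pamp}(ii)]
An amplifier of order $n$ is also one of any smaller order, so we may
assume that $n$ is large. Let $N=3n$, and choose $K$ comparable to
$N^{1/6}$. Let $f_0$ be equal to $P_{1/4}$ on $\T\times[0,\frac14]$ and
to $0$ elsewhere. We apply \eqref{direct} $2\log_2K$ times, and then
Lemma~\ref{lmix}. This turns $f_0$ into a mixed pattern $f_1(y)$, at a
cost of at most $C(K^5+N/K)\leq Cn^{5/6}$.

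At each time the field vanishes for $y<0$, and is a constant horizontal
vector for $y>\frac12$. Identifying $y=-\frac14$ with $y=\frac34$ we
obtain a divergence-free field on $\T^2$. The tangential jump along the
seam adds $K^5/4$ to the cost. Since the field vanishes on a strip, its
$L^1$ norm is bounded by its total variation.

Reverse time, and let $\mathsf Y(x,y)$ be the vertical component of the
resulting area-preserving map. Then $f_0(\mathsf Y)=f_1$, so
$$
\Bigl|\int_{\T^2}e^{2\pi\ii\mathsf Y}f_1\Bigr|=
\Bigl|\int_0^{1/4}e^{2\pi\ii y}f_0(y)\,dy\Bigr|=:c_2>0.
$$
Since $f_1$ is mixed, $|\hat f_1(k)|\leq2\pi|k|2^{-N}$. So the
frequencies $|k|<e^n$ contribute at most $Ce^{3n}4^{-N}=o(1)$ to
$\|f_1\|_2^2$. As $\|f_1\|_2\leq1$, the projection of
$e^{2\pi\ii\mathsf Y}$ on the vertical frequencies $|k|\geq e^n$ has
norm at least $c_2/2$.

We reparametrize time, so that the field becomes smooth in $s$ and
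compactly supported in $(0,1)$, and we mollify it in space. This does
not increase the cost. By Ambrosio's stability theorem \cite{A}, the
flows of the mollifications of a bounded divergence-free field in
$L^1\bigl((0,1);BV(\T^2)\bigr)$ converge in measure to its unique
area-preserving flow. So we obtain a smooth field for which the last
lower bound holds with $c_2/4$.

Finally we set $\theta_1=2\pi y$ and $\theta_2=2\pi x$, and let this
field act on the arguments of the first two coordinates of $\C^4$. We
multiply it by a fixed smooth function of the four moduli, equal to $1$
on $\mathcal G$, which vanishes when one of the first two moduli is less
than $\frac12$ and is supported in the open ball of radius $5$. The
result is an amplifier of order $n$, with $c_0=(c_2/4)^2$, which
satisfies the required bound.
\end{proof}

\end{document}
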